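\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Cliff}{Cliff}
\DeclareMathOperator{\gon}{gon}
\newcommand{\Om}{\mathcal{O}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Defn}[1]{\textbf{#1}}

\title{Secant Planes and the Eisenbud--Lange--Martens--Schreyer Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 14H51; Secondary: 14H50, 14N10, 13D40}
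\keywords{Clifford index, Clifford dimension, gonality, secant plane, $h$-vector, Castelnuovo's formula}

\begin{document}

\begin{abstract}
The \emph{Clifford dimension} of a smooth curve is the smallest dimension of a linear series computing its Clifford index. In 1989 Eisenbud, Lange, Martens and Schreyer conjectured that a curve of Clifford dimension $r\ge3$ has genus $4r-2$ and Clifford index $2r-3$, and they verified this for $r\le 9$. We prove the conjecture for all $r$. More generally, we show that for $r \ge 3$ every nondegenerate curve of degree at least $4r-3$ in $\PP^r$ has a $(2r-2)$-secant $(r-2)$-plane, except for the half-canonical curves of the conjecture. The proof combines a lower bound on the $h$-vector of a section ring with a positivity theorem for Castelnuovo's secant formula.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Clifford dimension and main result}

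Let $C$ be a smooth irreducible complex projective curve of genus $g$ with canonical bundle $K$. We write line bundles additively. The \Defn{Clifford index} of a line bundle $M$ is
\[
  \Cliff(M)=\deg M-2h^0(M)+2=g+1-h^0(M)-h^1(M),
\]
and $M$ \Defn{contributes} if $h^0(M)\ge2$ and $h^1(M)\ge2$. For $g\ge4$, the Clifford index $\Cliff(C)$ of the curve is the minimum of $\Cliff(M)$ over all contributing $M$. A contributing bundle attaining the minimum \Defn{computes} it. The \Defn{Clifford dimension} of $C$ is the smallest value of $h^0(M)-1$ among such bundles.

Most curves have Clifford dimension $1$, and then the gonality is $\gon(C)=\Cliff(C)+2$. The other curves are called \Defn{exceptional}. Coppens and Martens \cite{CM} proved that they satisfy $\gon(C)=\Cliff(C)+3$. The curves of Clifford dimension $2$ are the smooth plane curves of degree at least $5$. Those of Clifford dimension $3$ are the complete intersections of two cubic surfaces \cite{Martens}. In 1989 Eisenbud, Lange, Martens and Schreyer constructed curves of every Clifford dimension $r\ge3$ on K3 surfaces \cite[Theorem 4.3]{ELMS} and made the following conjecture.

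\begin{conj}[{\cite[p.~175]{ELMS}}]\label{conj:elms}
Let $C$ have Clifford dimension $r\ge3$. Then:
\begin{enumerate}
\item[(a)] $C$ has genus $4r-2$ and Clifford index $2r-3$.
\item[(b)] Exactly one line bundle $L$ computes the Clifford index.
\item[(c)] $2L=K$, and $L$ embeds $C$ in $\PP^r$ as an arithmetically Cohen--Macaulay curve.
\item[(d)] $C$ has gonality $2r$. Its pencils of degree $2r$ form a one-dimensional family, and each is of the form $|L-D|$ with $D$ effective of degree $2r-3$.
\end{enumerate}
\end{conj}

They proved that (a) implies (b)--(d) \cite[Theorems 3.6 and 3.7]{ELMS}. They also showed that a counterexample would have $r\ge10$ and $g\ge 8r-7$. Later work settled the conjecture for curves on del Pezzo surfaces \cite{KnDP}, K3 surfaces \cite{KnK3} and Enriques surfaces \cite{KL}. To our knowledge, it has remained open for every $r\ge10$.

\begin{thm}\label{thm:elms}
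Conjecture \ref{conj:elms} holds for every $r\ge3$.
\end{thm}

We deduce this from a statement about arbitrary linear series. A $g^r_d$ is a pair $(V,L)$ with $\deg L=d$ and $V\subseteq H^0(L)$ of dimension $r+1$. For an effective divisor $E$, let $V(-E)$ be the space of sections in $V$ vanishing on $E$. We say that $V$ has an \Defn{$e$-secant $(r-2)$-plane} if $\dim V(-E)\ge2$ for some effective $E$ of degree $e$. Coppens and Martens \cite{CM} showed that a nondegenerate curve of degree $d\ge4r-7$ in $\PP^r$ has a $(2r-3)$-secant $(r-2)$-plane. Our main result adds one more point. This reaches the case in which only finitely many such planes are expected.

\begin{thm}\label{thm:main}
Let $(V,L)$ be a $g^r_d$ on $C$ with $r\ge3$, and assume that $d\ge4r-3$ or $d\le g-1$. If $V$ has no $(2r-2)$-secant $(r-2)$-plane, then
\[
  d=4r-3,\qquad g=4r-2,\qquad V=H^0(L),\qquad 2L=K.
\]
Moreover, $\Cliff(C)=2r-3$ and $L$ is the only line bundle computing it.
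\end{thm}

\begin{ex}
The statement is false for $r=2$, since a smooth plane curve of any degree has no $2$-secant point. Some hypothesis on $d$ is needed as well, as rational normal curves show.
\end{ex}

\subsection{Applications}

We begin with the conjecture.

\begin{proof}[Proof of Theorem \ref{thm:elms}]
Let $c=\Cliff(C)$, and let $L$ compute $c$ with $h^0(L)=r+1$, so that $d=\deg L=c+2r$. The bundle $K-L$ also computes $c$. Hence $h^1(L)\ge r+1$, which means $d\le g-1$.

Suppose that $h^0(L-E)\ge2$ for an effective $E$ of degree $2r-2$. Then $L-E$ contributes, and $\Cliff(L-E)=c+4-2h^0(L-E)$. This forces $h^0(L-E)=2$, so $C$ has Clifford dimension $1$, a contradiction. Thus Theorem \ref{thm:main} applies to $H^0(L)$ and gives (a), (b) and $2L=K$. The remaining assertions follow from (a) by the result of \cite{ELMS} quoted above.
\end{proof}

In particular, the gonality determines the Clifford index outside two explicit families.

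\begin{cor}
Let $g\ge4$ and $c=\Cliff(C)$. Then $\gon(C)=c+2$, unless $C$ is a smooth plane curve of degree $c+4$, or $c$ is odd, $g=2c+4$ and $C$ is as in Conjecture \ref{conj:elms}.
\end{cor}

\begin{proof}
Distinguish the cases of Clifford dimension $1$, $2$ and at least $3$.
\end{proof}

The next consequence makes no reference to the Clifford index.

\begin{cor}
Let $X\subseteq\PP^r$ be an integral nondegenerate curve of degree $d\ge4r-2$, where $r\ge3$. Then its normalization has a $(2r-2)$-secant $(r-2)$-plane, and therefore has gonality at most $d-2r+2$.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:main} to the series of hyperplane sections and project from the secant plane.
\end{proof}

\subsection{Outline of the proof of Theorem \ref{thm:main}}

Here we state two auxiliary theorems and derive Theorem \ref{thm:main} from them.

\begin{defn}\label{def:sparse}
A $g^r_d$ with $r\ge1$ is \Defn{sparse} if it has no $(2r-2)$-secant $(r-2)$-plane. A sparse $g^r_d$ is \Defn{minimal} if $r\ge3$, $d\le g-1$, and $C$ carries no sparse $g^q_e$ with $3\le q<r$ and $e\le g-1$.
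\end{defn}

As in \cite{ELMS}, the starting point is Castelnuovo's formula. The virtual number of $(2r-2)$-secant $(r-2)$-planes of a $g^r_d$ is
\begin{equation}\label{eq:N}
  N(d,g,r)=\sum_{i=0}^{r-1}\frac{(-1)^i}{r-i}\binom{d-r-i+1}{r-1-i}\binom{d-r-i}{r-1-i}\binom{g}{i};
\end{equation}
see \cite[Chapter VIII]{ACGH}, \cite{ELMS}, \cite{Farkas} and Remark \ref{rem:porteous}. Hence $N(d,g,r)=0$ for a sparse series. We do not try to find all integer zeros of \eqref{eq:N}. Instead, we bound the genus so tightly that it cannot pass the first zero.

For this we bound an $h$-vector from below, as in the work of Hofscheier, Katth\"an and Nill \cite{HKN} on spanning lattice polytopes. Following Stanley \cite{Stanley} and Harris \cite{Harris}, they bound the $h$-vector of a graded Cohen--Macaulay domain from below by using the position of the points of a general linear section. Their key observation is that the ring need not be generated in degree one, as long as its linear forms define a finite birational map. The section ring $\bigoplus_{j\ge0}H^0(jL)$ of a very ample bundle $L$ is of this kind. If we set
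\[
  \Delta(M)\coloneqq h^0(M+L)-2h^0(M)+h^0(M-L),
\]
then its $h$-vector is given by $h_{j+1}=\Delta(jL)$. The uniform position argument of \cite{HKN} shows that every entry between the first and the last is at least $r-1$.

We need a bound about twice as large. To get it, we work with a divisor of degree $2r-3$ spanning a plane of codimension two. Sparseness provides a substitute for uniform position on this divisor (Lemma \ref{lem:position}). The outcome is our first auxiliary theorem, which is proved in Sections \ref{sec:sparse} and \ref{sec:hvector}.

\begin{thm}[$h$-vector bound]\label{main-1}
Let $(V,L)$ be a minimal sparse $g^r_d$. Then $d\ge4r-3$, and $\Delta(M)\ge2r-3$ for every contributing line bundle $M$.
\end{thm}

The second is purely numerical, and is proved in Section \ref{sec:number}.

\begin{thm}[Positivity of Castelnuovo's number]\label{main-2}
Let $r\ge3$, $d\ge4r-3$ and $g\ge0$ be integers. Assume that
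\begin{equation}\label{eq:genus}
  2g-2\le t\bigl(2d-3-(2r-3)t\bigr)\quad\text{for some integer } t\ge2 .
\end{equation}
Then $N(d,g,r)\ge0$, with equality only for $(d,g)=(4r-3,4r-2)$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $(V,L)$ be sparse. If $d\ge4r-3$ and $g\le d$, then \eqref{eq:genus} holds with $t=2$. So $N(d,g,r)>0$, which is impossible. We may therefore assume that $d\le g-1$. Then $h^1(L)\ge h^0(L)\ge r+1$.

Suppose first that $(V,L)$ is minimal. Let $t$ be the smallest positive integer with $h^1(tL)\le1$, so $t\ge2$. The bundles $jL$ with $1\le j<t$ contribute. Summing the inequalities $\Delta(jL)\ge2r-3$ twice, starting from $h^0(\Om_C)=1$ and $h^0(L)\ge r+1$, we get
\[
  h^0(tL)\ge 1+tr+(2r-3)\binom t2 .
\]
By Riemann--Roch, $g\le td+2-h^0(tL)$, and \eqref{eq:genus} follows. Since $N(d,g,r)=0$, Theorem \ref{main-2} gives $d=4r-3$ and $g=4r-2$.

Now $2L$ has degree $2g-2$, so $h^0(2L)\le g$, with equality only if $2L=K$. On the other hand, $\Delta(L)\ge2r-3$ says that
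\[
  h^0(2L)\ge2h^0(L)+2r-4\ge4r-2=g .
\]
Hence $2L=K$ and $V=H^0(L)$. In particular, $\Cliff(L)=2r-3$.

Let $M\ne L$ be any other contributing bundle. We claim that $\Cliff(M)\ge2r-2$. After replacing $M$ by $K-M$ if necessary, we have $\deg M\le g-1=d$, so $h^0(M-L)=0$. Riemann--Roch gives $h^0(M+L)=\deg M+h^0(L-M)$. Therefore
\[
  2r-3\le\Delta(M)=\Cliff(M)-2+h^0(L-M).
\]
If $h^0(L-M)\ge2$, then sparseness forces both $M$ and $L-M$ to have degree at most $2r-3$, contradicting $d=4r-3$. So $h^0(L-M)\le1$, and the claim follows. This proves the theorem for minimal series.

In general, choose a minimal sparse series $(V_0,L_0)$ on $C$, of dimension $r_0\le r$. We have just seen that $g=4r_0-2$, so
\[
  \Cliff(L)\le d-2r\le g-1-2r_0=2r_0-3=\Cliff(C).
\]
Thus $L=L_0$ and $V=V_0$.
\end{proof}

\subsection{What's next?}

Theorem \ref{thm:elms} determines the invariants of exceptional curves, but it does not describe their moduli. It would also be interesting to have analogues of Theorem \ref{thm:main} for secant planes of codimension three or more. The pencil used in Section \ref{sec:hvector} would then have to be replaced by a larger linear series.

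\subsection{Organization of the paper}

Section \ref{sec:sparse} studies the position of divisors with respect to a minimal sparse series and proves the bound $d\ge4r-3$. Section \ref{sec:hvector} completes the proof of Theorem \ref{main-1}. Section \ref{sec:number} proves Theorem \ref{main-2} and can be read independently.

\section{Sparse linear series}\label{sec:sparse}

\subsection{Conditions imposed by divisors}

Let $(V,L)$ be a linear series and $E$ an effective divisor. We regard $V(-E)$ also as a subspace of $H^0(L-E)$, and we put
\[
  \rho_V(E)\coloneqq\dim V-\dim V(-E).
\]
This is the dimension of the image of $V$ in $H^0(L|_E)$. For a line bundle $M$, we abbreviate $\rho_{H^0(M)}$ to $\rho_M$. We call $E$ \Defn{independent} for $M$ if $\rho_M(E)=\deg E$, and \Defn{dependent} otherwise. A dependent divisor all of whose proper effective subdivisors are independent is a \Defn{circuit}. Every dependent divisor contains a circuit, and circuits are nonzero. Riemann--Roch gives
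\begin{equation}\label{eq:RR}
  h^0(M+E)=h^0(M)+\deg E-\rho_{K-M}(E).
\end{equation}

The following lemma plays a role similar to that of products of separating forms in \cite[Section 4.2]{HKN}. Circuits were used in a similar way by Green and Lazarsfeld \cite{GL}. For reduced $E$, the inequality is the two-factor case of the splitting theorem of Lovitz and Petrov \cite{LP}.

\begin{lem}\label{lem:circuit}
Let $(V,L)$ be a linear series, $M$ a line bundle, and $E$ a circuit for $M+L$. Then
\[
  \rho_{M+L}(E)=\deg E-1\qquad\text{and}\qquad\rho_M(E)+\rho_V(E)\le\deg E .
\]
\end{lem}

\begin{proof}
Trivialize $M$ and $L$ near $E$. Let $U_1$, $U_2$ and $U$ be the images of $H^0(M)$, $V$ and $H^0(M+L)$ in the ring $\Om_E$. Then $U_1U_2\subseteq U\ne\Om_E$.

For $p$ in the support of $E$, let $I_p$ be the one-dimensional kernel of $\Om_E\to\Om_{E-p}$. Since $E-p$ is independent, $U+I_p=\Om_E$. Hence $U$ is the kernel of a linear form $\xi$ that is nonzero on every $I_p$. This gives the first assertion.

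Every nonzero ideal of $\Om_E$ contains some $I_p$, so the bilinear form $(a,b)\mapsto\xi(ab)$ is nondegenerate. The subspaces $U_1$ and $U_2$ are orthogonal for this form, whence $\dim U_1+\dim U_2\le\deg E$.
\end{proof}

We also recall the base-point-free pencil trick \cite[Chapter III, \S3]{ACGH}.

\begin{lem}\label{lem:trick}
Let $W\subseteq H^0(A)$ be a base-point-free pencil and $U\subseteq H^0(M)$ a subspace. Put
\[
  (U:W)\coloneqq\{s\in H^0(M-A)\,:\, sW\subseteq U\}.
\]
Then $h^0(M+A)\ge2\dim U-\dim(U:W)$. In particular, $h^0(M+A)+h^0(M-A)\ge2h^0(M)$.
\end{lem}

\begin{proof}
Let $w_1,w_2$ be a basis of $W$. The kernel of $W\otimes H^0(M)\to H^0(M+A)$ consists of the tensors $w_1\otimes sw_2-w_2\otimes sw_1$ with $s\in H^0(M-A)$. Such a tensor lies in $W\otimes U$ exactly when $sW\subseteq U$.
\end{proof}

\subsection{A position property}

For the rest of this section and throughout Section \ref{sec:hvector}, $(V,L)$ is a minimal sparse $g^r_d$. Passing to subdivisors shows that
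\begin{equation}\label{eq:sparse}
  \dim V(-E)\ge2\quad\Longrightarrow\quad\deg E\le2r-3 .
\end{equation}

A pencil is never sparse (take $E=0$). A $g^2_e$ is sparse if and only if it embeds $C$ as a smooth plane curve. Minimality does not exclude such a series, so we deal with it separately. We use a standard consequence of Max Noether's theorem \cite[Theorem 2.1]{Hartshorne}: a smooth plane curve of degree $e\ge5$ has Clifford index $e-4$, and only $\Om_C(1)$ and $K-\Om_C(1)$ compute it.

\begin{lem}\label{lem:plane}
If $C$ carries a sparse $g^2_e$, then $d-e\ge2r-3$.
\end{lem}

\begin{proof}
We have $g>d\ge r\ge3$, so $e\ge5$. Since $h^1(L)\ge h^0(L)\ge4$, the bundle $L$ contributes and is neither $\Om_C(1)$ nor $K-\Om_C(1)$. Thus $d-2r\ge\Cliff(L)\ge e-3$.
\end{proof}

For a bundle computing the Clifford dimension, the results in the rest of this section go back to \cite[Section 3]{ELMS}. We need them under the hypothesis of Definition \ref{def:sparse}.

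\begin{lem}\label{lem:position}
Let $E$ be a nonzero effective divisor.
\begin{enumerate}
\item If $\dim V(-E)\ge2$, then $\deg E\le2\rho_V(E)-1$.
\item The same inequality holds whenever $\deg E\le2r-1$.
\item There is an effective divisor $D$ of degree $2r-3$ such that $V(-D)\subseteq H^0(L-D)$ is a base-point-free pencil.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Assume first that $\rho_V(E)\ge1$, and put $q=r-\rho_V(E)$, so that $1\le q<r$. We claim that the $q$-dimensional series $(V(-E),L-E)$ is not sparse. This is clear for $q=1$, and it follows from minimality for $q\ge3$. If $q=2$ and the series were sparse, then $\deg E\ge2r-3$ by Lemma \ref{lem:plane}. As $\dim V(-E-p)\ge2$ for every point $p$, this would contradict \eqref{eq:sparse}.

Hence there is an effective $E'$ of degree $2q-2$ with
\begin{equation}\label{eq:extend}
  \dim V(-E-E')\ge2 .
\end{equation}
By \eqref{eq:sparse}, $\deg E+2q-2\le2r-3$, which is the desired inequality.

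If $\rho_V(E)=0$, choose a point $p$ with $\rho_V(E+p)=1$. The previous case gives $\deg E+1\le1$, which is absurd. In particular, $V$ is base-point-free.

(2) Either (1) applies, or $\rho_V(E)\ge r$.

(3) Take for $E$ a single point, so that $q=r-1$, and put $D=E+E'$ with $E'$ as in \eqref{eq:extend}. Then $\deg D=2r-3$ and $\dim V(-D)\ge2$. By \eqref{eq:sparse}, $\dim V(-D-p)\le1$ for every point $p$. So $V(-D)$ has dimension $2$ and no base points.
\end{proof}

We fix a divisor $D$ as in (3) from now on.

\subsection{A lower bound on the degree}

\begin{prop}\label{prop:degree}
We have $d\ge4r-3$.
\end{prop}

\begin{proof}
A circuit $E\le D$ for $2L$ would satisfy $2\rho_V(E)\le\rho_L(E)+\rho_V(E)\le\deg E$ by Lemma \ref{lem:circuit}. This contradicts Lemma \ref{lem:position}(2), so $D$ is independent for $2L$.

Let $W=V(-D)$ and $m=\dim(V:W)$. By Lemma \ref{lem:trick},
\[
  h^0(2L)=2r-3+h^0(2L-D)\ge4r-1-m .
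\]
If $2L$ is special, then $h^0(2L)\le d+1$ by Clifford's theorem. Otherwise $h^0(2L)=2d-g+1\le d$. In both cases,
\begin{equation}\label{eq:dm}
  d\ge4r-2-m .
\end{equation}

Suppose that $m\ge2$. Let $F$ be the zero divisor of a nonzero $w\in W\subseteq H^0(L-D)$. It has degree $d-2r+3>0$. Since $w\cdot(V:W)\subseteq V(-F)$, Lemma \ref{lem:position}(1) gives $d-2r+3\le2(r+1-m)-1$. This says $d\le4r-2-2m$, contradicting \eqref{eq:dm}. Hence $m\le1$ and $d\ge4r-3$.
\end{proof}

\begin{cor}\label{cor:pencil}
For every base-point-free pencil $W\subseteq H^0(A)$, we have $h^0(L+A)\ge2r+1$.
\end{cor}

\begin{proof}
By Lemma \ref{lem:trick}, it suffices to show that $\dim(V:W)\le1$. Suppose not, and pick nonzero $s\in(V:W)$ and $w\in W$. The subspace $sW$ of $V$ vanishes on a divisor of degree $d-\deg A$. The subspace $w\cdot(V:W)$ vanishes on a divisor of degree $\deg A$. Both have dimension at least $2$, so \eqref{eq:sparse} gives $d\le4r-6$. This contradicts Proposition \ref{prop:degree}.
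\end{proof}

\section{The $h$-vector of a minimal sparse series}\label{sec:hvector}

In this section we prove the inequality $\Delta(M)\ge2r-3$. Together with Proposition \ref{prop:degree}, this gives Theorem \ref{main-1}. We only need it for multiples of $L$ to bound the genus. Allowing all $M$, however, lets us pass to an extremal counterexample, much as in the isoperimetric method of additive combinatorics (cf.\ \cite{BSZ}).

\subsection{Extremal line bundles}

The Euler characteristic is an affine function of the degree, so Serre duality gives $\Delta(K-M)=\Delta(M)$. Call a line bundle $M$ \Defn{deficient} if it contributes and $\Delta(M)\le2r-4$. Call it \Defn{extremal} if it maximizes $h^0(M)+h^1(M)$ among deficient bundles.

By Clifford's theorem, this sum is at most $g+1$. So if a deficient bundle exists, then an extremal one exists. If $M$ is extremal, then so is $K-M$.

\begin{lem}\label{lem:extremal}
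Let $M$ be extremal, and let $E$ be an effective divisor of degree at most $2r-1$ that is dependent for $M+L$. Then
\[
  h^0(M-E)\le1\qquad\text{and}\qquad2h^0(M)\le\deg E+1 .
\]
\end{lem}

\begin{proof}
We may replace $E$ by a circuit contained in it. Lemma \ref{lem:circuit} and Lemma \ref{lem:position}(2) then give
\begin{equation}\label{eq:half}
  2\rho_M(E)\le2\deg E-2\rho_V(E)\le\deg E-1=\rho_{M+L}(E).
\end{equation}
Put $M'=M-E$. By \eqref{eq:half},
\[
  \Delta(M')=\Delta(M)-\rho_{M+L}(E)+2\rho_M(E)-\rho_{M-L}(E)\le\Delta(M).
\]
By \eqref{eq:RR} and \eqref{eq:half},
\[
  h^0(M')+h^1(M')=h^0(M)+h^1(M)+\deg E-2\rho_M(E)>h^0(M)+h^1(M).
\]
As $M$ is extremal, $M'$ cannot contribute. Since $h^1(M')\ge h^1(M)\ge2$, this means $h^0(M')\le1$. Finally, $2h^0(M)\le2+2\rho_M(E)\le\deg E+1$.
\end{proof}

\subsection{The lower bound}

\begin{prop}\label{prop:delta}
There is no deficient line bundle.
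\end{prop}

\begin{proof}
Otherwise, let $M$ be extremal. Replacing $M$ by $K-M$ if necessary, we may assume that $h^0(M)\le h^1(M)$, that is, $\deg M\le g-1$. Write $h^0(M)=q+1$, where $q\ge1$. In each of the following three cases we show that $\Delta(M)\ge2r-3$, which is a contradiction.

\smallskip
\emph{Case 1: $q\ge r-1$.}
Both $2h^0(M)$ and $2h^0(K-M)$ exceed $\deg D+1=2r-2$. By Lemma \ref{lem:extremal}, $D$ is independent for $M+L$ and for $K-M+L$. Put $A=L-D$. These two facts and \eqref{eq:RR} give
\[
  h^0(M+A)=h^0(M+L)-(2r-3),\qquad h^0(M-A)=h^0(M-L).
\]
Since $H^0(A)$ contains the base-point-free pencil $V(-D)$, Lemma \ref{lem:trick} yields $\Delta(M)\ge2r-3$.

\smallskip
\emph{Case 2: $q\le r-2$ and $H^0(M)$ is not sparse.}
Choose an effective $E$ of degree $2q-2$ with $h^0(M-E)\ge2$. By Lemma \ref{lem:extremal}, $E$ is independent for $M+L$. Take a pencil in $H^0(M-E)$ and remove its base divisor. This gives a base-point-free pencil in $H^0(A)$ for some $A$ with $h^0(M-E-A)\ge1$. By Corollary \ref{cor:pencil},
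\[
  h^0(M+L)=2q-2+h^0(M+L-E)\ge2q-2+h^0(L+A)\ge2q+2r-1 .
\]
Hence $\Delta(M)\ge2q+2r-1-2(q+1)=2r-3$.

\smallskip
\emph{Case 3: $q\le r-2$ and $H^0(M)$ is sparse.}
By minimality, $q=2$. So $M$ embeds $C$ as a smooth plane curve of degree $e=\deg M$. For a point $p$, the space $W=H^0(M-p)$ is a base-point-free pencil. A nonzero $s\in(V:W)$ would have a zero divisor of degree $d-e+1$, which is at least $2r-2$ by Lemma \ref{lem:plane}. As $sW\subseteq V$, this contradicts \eqref{eq:sparse}. Thus $(V:W)=0$.

Since $M+L$ is base-point-free, Lemma \ref{lem:trick} gives
\[
  h^0(M+L)=1+h^0(L+M-p)\ge2r+3 .
\]
Hence $\Delta(M)\ge2r+3-6=2r-3$.
\end{proof}

\begin{ex}
The bound is attained. For the curves of Conjecture \ref{conj:elms}, the section ring of $L$ has $h$-vector $(1,\,r-1,\,2r-3,\,r-1,\,1)$. The bound fails without sparseness. A smooth curve of type $(4,4)$ on a smooth quadric surface has $r=3$ and $d=8=g-1$, but $\Delta(L)=2$. The rulings of the quadric are $4$-secant lines.
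\end{ex}

\section{Positivity of Castelnuovo's number}\label{sec:number}

In this section we prove Theorem \ref{main-2}. It will follow from Propositions \ref{prop:small} and \ref{prop:large}.

\subsection{A generating function}

Put
\[
  n\coloneqq r-1,\qquad k\coloneqq d-2n,\qquad u\coloneqq g-k,\qquad\kappa\coloneqq k-\tfrac12 .
\]
The hypotheses of Theorem \ref{main-2} become $n\ge2$, $k\ge2n+1$ and, with $\tau=t-1$,
\begin{equation}\label{eq:u}
  u\le n+\tau\kappa-\bigl(n-\tfrac12\bigr)\tau^2\quad\text{for some integer }\tau\ge1 .
\end{equation}
The exceptional pair $(d,g)=(4r-3,4r-2)$ corresponds to $u=k=2n+1$.

Consider the hypergeometric series
\[
  H(x)\coloneqq{}_2F_1(k+1,k;2;x)=\sum_{j\ge0}\frac1{j+1}\binom{k+j}{j}\binom{k+j-1}{j}x^j ,
\]
and write $F(x)\coloneqq(1-x)^gH(x)=\sum_{i\ge0}a_ix^i$. Substituting $j=n-i$ in \eqref{eq:N} shows that
\[
  N(d,g,r)=a_n .
\]

\begin{rem}\label{rem:porteous}
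For convenience, we recall why $a_n$ vanishes for a sparse series. On the symmetric product $C^{(2n)}$, the secant divisors form the locus where the evaluation map from $V$ to the tautological bundle $L^{[2n]}$ has rank at most $n$. If this locus is empty, then Porteous' formula gives $c_n^2-c_{n+1}c_{n-1}=0$, where $c_i=c_i(L^{[2n]})$. By \cite[Chapter VIII]{ACGH},
\[
  \sum_i c_iy^i=(1-\eta y)^{g-k-1}\exp\Bigl(\frac{\theta y}{1-\eta y}\Bigr),\qquad\eta^{2n-i}\theta^i=i!\binom gi ,
\]
where $\eta$ is the class of the divisors containing a fixed point and $\theta$ is the pullback of the theta class. So for $i+j=2n$, the number $c_ic_j$ is the coefficient of $y^iz^j$ in $(1-yz)^g(1-y)^{-k-1}(1-z)^{-k-1}$. This gives $c_n^2-c_{n+1}c_{n-1}=a_n$.
\end{rem}

\subsection{Small genus}

\begin{prop}\label{prop:small}
Let $k\ge2n+1$ and $u\le k$. Then $a_n\ge0$, with equality only for $u=k=2n+1$.
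\end{prop}

\begin{proof}
Euler's transformation gives $H(x)=(1-x)^{1-2k}\,{}_2F_1(1-k,2-k;2;x)$. Therefore
\[
  F(x)=(1-x)^{u-k+1}\sum_{j=0}^{k-2}G_jx^j,\qquad G_j=\frac1{j+1}\binom{k-1}{j}\binom{k-2}{j}>0 .
\]
Note that $n\le k-2$. If $u<k$, then the first factor has nonnegative coefficients and constant term $1$, so $a_n\ge G_n>0$. If $u=k$, then
\[
  a_n=G_n-G_{n-1}=G_{n-1}\Bigl(\frac{(k-n)(k-n-1)}{n(n+1)}-1\Bigr).
\]
This is zero for $k=2n+1$ and positive for $k>2n+1$.
\end{proof}

\subsection{Large genus}

Now assume that $u>k$. For $0\le i\le n$, put
\[
  b_i\coloneqq\frac{(i+1)!\,a_i}{u(u-1)\cdots(u-i+1)},
\]
and put $b_{-1}\coloneqq0$. Then $b_0=1$. Since $u>n$, each $b_i$ has the same sign as $a_i$.

\begin{lem}\label{lem:rec}
For $1\le i\le n$, we have
\[
  b_i=(\lambda_i-2)\,b_{i-1}-b_{i-2},\qquad\text{where}\quad\lambda_i\coloneqq\frac{k(k-1)}{i(u-i+1)} .
\]
\end{lem}

\begin{proof}
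The series $H$ satisfies $x(1-x)H''+(2-(2k+2)x)H'-k(k+1)H=0$. Substituting $H=(1-x)^{-g}F$ and $g=u+k$, we obtain
\[
  x(1-x)^2F''+(1-x)\bigl(2+(2u-2)x\bigr)F'+\bigl(2u-k(k-1)+u(u-1)x\bigr)F=0 .
\]
With $a_{-1}=0$, the coefficient of $x^{i-1}$ gives
\[
  i(i+1)\,a_i=\bigl(k(k-1)-2i(u-i+1)\bigr)a_{i-1}-(u-i+1)(u-i+2)\,a_{i-2}.
\]
Now divide by $u(u-1)\cdots(u-i+1)/(i-1)!$.
\end{proof}

\begin{prop}\label{prop:large}
Let $n\ge2$ and $u>k\ge2n+1$, and assume \eqref{eq:u}. Then $a_n>0$.
\end{prop}

\begin{proof}
For $\tau=1$, inequality \eqref{eq:u} reads $u\le k$. So $\tau\ge2$. We will use that $k(k-1)=\kappa^2-\frac14$, and that $(\kappa-m)^2\ge\frac14$ for every integer $m$.

Let $1\le i\le n-1$. Completing the square in \eqref{eq:u} gives
\[
  4i(u-i+1)\le\kappa^2-(\kappa-2i\tau)^2-4i\Bigl(\bigl(n-i-\tfrac12\bigr)\tau^2-(n-i+1)\Bigr).
\]
Since $\tau\ge2$, the last bracket is at least $3(n-i-1)\ge0$. Hence
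\begin{equation}\label{eq:lambda}
  \lambda_i\ge4\qquad\text{for }1\le i\le n-1 .
\end{equation}
By Lemma \ref{lem:rec},
\[
  (b_i-b_{i-1})-(b_{i-1}-b_{i-2})=(\lambda_i-4)\,b_{i-1}.
\]
Induction now shows that the $n$ differences $b_i-b_{i-1}$ with $0\le i\le n-1$ are nondecreasing and at least $1$. Their sum is $b_{n-1}$. Therefore
\begin{equation}\label{eq:convex}
  b_{n-1}>0\qquad\text{and}\qquad b_{n-2}\le\bigl(1-\tfrac1n\bigr)b_{n-1}.
\end{equation}

If $n\ge3$, then \eqref{eq:lambda} for $i=n-1$ gives
\[
  k(k-1)\ge4(n-1)(u-n+2)>(3n-1)(u-n+1).
\]
So $\lambda_n-2>1-\frac1n$, and $b_n>0$ by Lemma \ref{lem:rec} and \eqref{eq:convex}.

If $n=2$, then \eqref{eq:u} gives
\[
  5(u-1)\le\kappa^2-\bigl(\kappa-\tfrac52\tau\bigr)^2-\tfrac54(\tau^2-4)\le\kappa^2-\tfrac14 .
\]
For the last step, use the square when $\tau=2$ and the final term when $\tau\ge3$. Thus $\lambda_2\ge\frac52$, and together with $\lambda_1\ge4$ we get
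\[
  b_2=(\lambda_2-2)(\lambda_1-2)-1\ge0 .
\]
Equality would require $4u=k(k-1)=5(u-1)$, that is, $u=5$. This is excluded by $u>k\ge5$.
\end{proof}

This completes the proof of Theorem \ref{main-2}, and with it the proofs of Theorems \ref{thm:main} and \ref{thm:elms}.

\begin{ex}
The hypothesis \eqref{eq:genus} cannot be weakened in general. For $r=3$ and $d=10$, it says that $g\le13$. Here $N(10,g,3)=\frac12(g^2-43g+392)$, which equals $1$ for $g=13$ and $-7$ for $g=14$. Moreover, $N(9,g,3)=\frac12(g-10)(g-21)$, so Castelnuovo's number does have integer zeros outside the range \eqref{eq:genus}.
\end{ex}

\end{document}
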